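\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\Cscr}{\mathcal C}
\newcommand{\Fscr}{\mathcal F}
\newcommand{\Mscr}{\mathcal M}
\newcommand{\Pscr}{\mathcal P}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cco}{\operatorname{\overline{co}}}
\DeclareMathOperator{\diam}{diam}

\title[A Markovian superposition principle]{Nonlinear Markov processes without linearized uniqueness: a Markovian superposition principle}
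\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every probability solution to a Fokker--Planck equation with integrable coefficients is the curve of one-dimensional time marginals of a \emph{Markovian} solution to the corresponding SDE. No regularity, ellipticity or uniqueness is assumed. Consequently, the nonlinear Markov cores of Abedi--Bechtold--Rehmeier and the time-inhomogeneous nonlinear Markov processes of Rehmeier--R\"ockner exist without the extremality hypothesis under which they were constructed. The same holds for time-homogeneous flows whose stationary points are non-degenerate. The non-uniqueness of nonlinear Markov cores, previously obtained for explicit self-similar solutions, follows as soon as one solution has a density which is positive on some open set. The proofs rest on a selection theorem for convex sets of Hilbert space contractions. This theorem also yields Kellerer's theorem in every dimension, for the Markov property in the natural filtration.
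\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We begin with the linear situation. Let $\mu=(\mu_t)_{t\ge0}$ be a weakly continuous curve of probability measures on $\R^d$ which solves the Fokker--Planck equation (FPE)
\begin{equation}\label{FPE}
\partial_t\mu_t=\partial_{ij}\big(a_{ij}(t,x)\mu_t\big)-\partial_i\big(b_i(t,x)\mu_t\big).
\end{equation}
Here $a$ and $b$ are Borel, $a$ is symmetric and non-negative definite, and
\begin{equation}\label{int}
\int_0^T\!\!\int_{\R^d}\big(|a(t,x)|+|b(t,x)|\big)\,d\mu_t(x)\,dt<\infty\qquad\text{for all }T>0.
\end{equation}
Throughout, \eqref{int} is part of the notion of a solution. By the Ambrosio--Figalli--Trevisan superposition principle \cite{Tre}, the SDE with drift $b$ and diffusion coefficient $\sqrt{2a}$ has a weak solution with marginals $\mu_t$. If the FPE has a suitable uniqueness property, this solution is Markov. Without uniqueness, Krylov's selection \cite[Ch.~12]{SV} provides Markov solutions for bounded continuous coefficients, but it does not allow one to prescribe their marginals.

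\subsubsection*{Nonlinear FPEs and the extremality hypothesis}
Prescribing the marginals is unavoidable for the nonlinear FPE
\begin{equation}\label{NFPE}
\partial_t\mu_t=\partial_{ij}\big(a_{ij}(x,\mu_t)\mu_t\big)-\partial_i\big(b_i(x,\mu_t)\mu_t\big)
\end{equation}
and its McKean--Vlasov SDE (MV-SDE)
\begin{equation}\label{MV}
dX_t=b(X_t,\mathcal L(X_t))\,dt+\sqrt{2a(X_t,\mathcal L(X_t))}\,dW_t,
\end{equation}
since they enter the coefficients. Following McKean \cite{McK}, Rehmeier and R\"ockner \cite[Thm.~3.8]{RR} lift a flow of solutions to \eqref{NFPE} to a nonlinear Markov process of solutions to \eqref{MV}. They assume that each curve of the flow is an extreme point among the solutions to its linearized FPE with the same initial datum. This is equivalent to a restricted uniqueness property of the linearized FPE.

Abedi, Bechtold and Rehmeier \cite[Thm.~4.6]{ABR} start from solutions $\mu^z$ with $\mu^z_0=\delta_z$ for which $(t,z)\mapsto\mu^z_t$ is injective. Assuming extremality from all positive starting times, they construct a \emph{nonlinear Markov core}. They verify this hypothesis for many Fokker--Planck interpretations of the heat kernel and of the Barenblatt solutions, and conclude that a nonlinear Markov process is not determined by its one-dimensional time marginals \cite[Thm.~1.1]{ABR}. Each application of their construction theorem requires a uniqueness result for a linear, often degenerate, PDE. We show that no such result is needed for existence.

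\subsubsection*{List of main results}
The Markov property always refers to the natural filtration. All notions are recalled in Section~\ref{sec:prelim}.

\medskip\noindent\textbf{(i)} (Section~\ref{sec:lift}). The superposition principle holds within the class of Markov processes.

\begin{theorem}\label{thm:SP}
For every solution $\mu$ to \eqref{FPE}, the corresponding SDE has a Markov solution path law with one-dimensional time marginals $\mu_t$, $t\ge0$. The same is true for \eqref{NFPE} and \eqref{MV}.
\end{theorem}

\noindent\textbf{(ii)} (Sections~\ref{sec:lift} and~\ref{sec:stat}). These laws can be chosen consistently along a flow. By a \emph{lift} of a flow we mean a nonlinear Markov process which consists of solution path laws to the MV-SDE and has the flow as its marginals.

\begin{theorem}\label{thm:flow}\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item Let $\mu^z$, $z\in\R^d$, be solutions to \eqref{NFPE} with $\mu^z_0=\delta_z$ such that $(t,z)\mapsto\mu^z_t$ is injective. Then there is a nonlinear Markov core for $\{\mu^z\}$ which consists of solution path laws to \eqref{MV}.
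\item Every time-inhomogeneous flow of solutions to \eqref{NFPE} has a time-inhomogeneous lift. Here the coefficients may also depend on $t$.
\item A time-homogeneous flow has a time-homogeneous lift if and only if, for each of its stationary points $\zeta$, there is a shift-invariant Markov solution path law with marginals $\zeta$. Such a law exists whenever $a(\cdot,\zeta)$ is invertible $\zeta$-a.e.
\end{enumerate}
\end{theorem}

Parts (a) and (b) are the existence statements of \cite[Thm.~4.6]{ABR} and \cite[Thm.~3.8]{RR} with the extremality hypothesis deleted. Without that hypothesis, Markov solutions with given marginals need not be unique, and there may be no strongly Markovian one (Remark~\ref{rem:sharp}). One question is left open: we do not know whether the law required in (c) also exists at every degenerate stationary point.

\medskip\noindent\textbf{(iii)} (Section~\ref{sec:many}). Non-uniqueness of nonlinear Markov cores is a general phenomenon. Call a pair $(a,b)$ \emph{admissible} for $\{\mu^z\}$ if every $\mu^z$ solves \eqref{NFPE} with these coefficients. We identify two pairs if, for every $z$, they agree at $(x,\mu^z_t)$ for $\mu^z_t\,dt$-a.e.\ $(t,x)$.

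\begin{theorem}\label{thm:many}
Let $\{\mu^z\}$ be as in Theorem~\ref{thm:flow}\textup{(a)}. For every admissible pair there is a nonlinear Markov core for $\{\mu^z\}$ which solves its MV-SDE, and different pairs have different cores. If one curve $\mu^z$ has a density which is a.e.\ positive on some non-empty open subset of $(0,\infty)\times\R^d$, then there are at least continuum many such cores.
\end{theorem}

For example, we obtain cores with additive noise for the Barenblatt solutions to the porous medium equation for all $m>1$, and to the $p$-Laplace equation for all $p>2$. For the porous medium equation with $1<m<2$, such a core was constructed, and shown to be unique, in \cite[Prop.~6.5]{ABR}.

\medskip\noindent\textbf{(iv)} (Section~\ref{sec:kellerer}). Every family of probability measures on $\R^d$ which increases in convex order is the family of marginals of a Markov martingale. For $d=1$ this is Kellerer's theorem \cite{Kel}. The case $d\ge2$ is listed as open in \cite{BJ1}.

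\subsubsection*{Details on main results and earlier work}
By gluing, one can make a solution Markov at finitely many times without changing its marginals. The difficulty is that the Markov property may be lost in weak limits, because the composition of transition operators is not jointly weakly continuous.

On the real line, continuity is restored by working with Lipschitz kernels \cite{Kel} or with increasing kernels. The latter is the approach of Boubel and Juillet \cite{BJ1,BJ2}, who obtain Markov representations of curves of finite energy in the Wasserstein space over $\R$. In higher dimensions, Pammer, Robinson and Schachermayer \cite{PRS} construct Markov martingales after a Gaussian regularization of the marginals. Athreya, Borkar and Gadhiwala \cite{ABG} find Markov processes with given marginals under assumptions on the generator, or by minimizing the entropy relative to a Markovian reference law. Pitcho studies limits of successive gluings under a regularity hypothesis on the path measure \cite{Pit1}, and vector fields which are singular over a countable set of times \cite{Pit2}. Beznea, C\^impean and R\"ockner \cite{BCR} obtain the strong Markov property in the superposition principle, under assumptions which include restricted uniqueness.

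We use convexity in place of regularity. Theorem~\ref{thm:select} says that any family of compact convex sets of contractions which is stable under composition contains a solution of the Chapman--Kolmogorov equations. In a minimal such family, every set is the closed convex hull of products over arbitrarily fine grids. A strongly exposed point is therefore a \emph{strong} limit of such products, and strong limits are compatible with composition. Using well-ordered rather than finite grids gives the Markov property at every time, with no exceptional set. The combination of minimality with the geometry of weakly compact convex sets is modelled on the Namioka--Asplund proof of the Ryll-Nardzewski fixed point theorem \cite{NA}.

\subsubsection*{Organization of the paper}
\textbf{Section~\ref{sec:prelim}} collects definitions and standard facts. \textbf{Section~\ref{sec:select}}, which can be read on its own, proves the selection theorem. It is applied to FPEs in \textbf{Section~\ref{sec:lift}}, and stationary points are treated in \textbf{Section~\ref{sec:stat}}. \textbf{Sections~\ref{sec:many}} and \textbf{\ref{sec:kellerer}} contain the results in (iii) and (iv).

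\subsubsection*{Notation}
We write $\Pscr$ for the probability measures on $\R^d$, and sum over repeated indices. On $\Cscr=C([0,\infty);\R^d)$ we set $\pi_t(w)=w(t)$, $\Pi_t(w)=w(t+\cdot)$ and $\Fscr_t=\sigma(\pi_s:s\le t)$. For a law $P$ on $\Cscr$, we put $P_t=P\circ\pi_t^{-1}$ and denote by $P(\,\cdot\,|\,\pi_0=y)$ its disintegration with respect to $\pi_0$. Measures carry the weak topology. Hilbert spaces are real. Unless stated otherwise, operators carry the weak operator topology, and $\cco$ is the closed convex hull in this topology.

\section{Preliminaries on FPEs and nonlinear Markov processes}\label{sec:prelim}

\subsection{Solutions and solution path laws}
Let $L_t\varphi=a_{ij}(t,\cdot)\partial_{ij}\varphi+b_i(t,\cdot)\partial_i\varphi$. A \emph{solution} to \eqref{FPE} is a weakly continuous curve $(\mu_t)_{t\ge0}\subseteq\Pscr$ which satisfies \eqref{int} and
\[
\int\varphi\,d\mu_t-\int\varphi\,d\mu_0=\int_0^t\!\!\int L_r\varphi\,d\mu_r\,dr,\qquad t\ge0,\ \varphi\in C_c^2(\R^d).
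\]
Given a solution $\mu$, let $\Mscr$ be the set of laws $P$ on $\Cscr$ such that $P_t=\mu_t$ for all $t$ and
\[
M^\varphi_t=\varphi(\pi_t)-\int_0^tL_r\varphi(\pi_r)\,dr
\]
is an $(\Fscr_t)$-martingale for every $\varphi\in C^2_c(\R^d)$. By the usual equivalence of martingale problems and SDEs, these are exactly the path laws of the weak solutions with marginals $\mu$. We write $\Mscr_s$ for the corresponding set for the shifted data $(\mu_{s+t},L_{s+t})_{t\ge0}$.

A curve $\mu$ solves \eqref{NFPE} if it solves \eqref{FPE} with the coefficients $a(x,\mu_t)$ and $b(x,\mu_t)$, which have to be defined and Borel for $t>0$. Then $\Mscr$ is the set of solution path laws to \eqref{MV} with marginals $\mu$. Thus the second assertion of Theorem~\ref{thm:SP} is a special case of the first.

A law $P$ is \emph{Markov} if $\E_P[h(\pi_t)|\Fscr_s]=\E_P[h(\pi_t)|\pi_s]$ a.s.\ for all $s<t$ and all bounded Borel $h$. If $P_s=Q_0$, the \emph{glued law} $P\otimes_sQ$ is defined by
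\begin{equation}\label{glue}
\E_{P\otimes_sQ}[\Phi\cdot(\Psi\circ\Pi_s)]=\E_Q[\widetilde\Phi(\pi_0)\Psi],\qquad \widetilde\Phi(\pi_s):=\E_P[\Phi|\pi_s],
\end{equation}
for bounded $\Fscr_s$-measurable $\Phi$ and bounded Borel $\Psi$. It follows $P$ until time $s$ and then continues with $Q$, conditioned to start at the current position.

\begin{lemma}\label{lem:M}
The set $\Mscr$ is non-empty, convex and compact. If $P\in\Mscr$ and $Q\in\Mscr_s$, then $P\circ\Pi_s^{-1}\in\Mscr_s$ and $P\otimes_sQ\in\Mscr$. Both operations preserve the Markov property.
\end{lemma}

\begin{proof}
That $\Mscr\neq\emptyset$ is the superposition principle \cite[Thm.~2.5]{Tre}. Convexity and the claims about shifts are clear. For $P\otimes_sQ$, the marginals, the martingale property and the Markov property are inherited from $P$ on $[0,s]$ and, by \eqref{glue}, from $Q$ on $[s,\infty)$. For two times on different sides of $s$, condition on $\Fscr_s$ first.

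Under $P\in\Mscr$, the process $\pi$ is a semimartingale with drift $\int b(r,\pi_r)dr$ and quadratic variation $2\int a(r,\pi_r)dr$. Fix $T$ and $R$, let $A=\{|a|+|b|\le R\}$, and put $Y_t=\pi_0+\int_0^t1_A(r,\pi_r)\,d\pi_r$. The inequalities of Burkholder--Davis--Gundy and Doob give, for $s,t\le T$,
\[
\E_P|Y_t-Y_s|^4\le c_{d,R,T}|t-s|^2,\qquad \E_P\sup_{t\le T}|\pi_t-Y_t|\le c_d\big(\delta_R+\sqrt{\delta_R}\big),
\]
where $\delta_R=\int_0^T\!\int1_{A^c}(|a|+|b|)\,d\mu_t\,dt\to0$ as $R\to\infty$. These bounds and the initial law do not depend on $P$. Hence $\Mscr$ is tight.

The set of laws with marginals $\mu$ is closed. On this set, $P\mapsto\E_P[\Phi\,(M_t^\varphi-M_s^\varphi)]$ is continuous for every bounded continuous $\Phi$. Indeed, approximating $L\varphi$ in $L^1(\mu_r\,dr)$ by bounded continuous functions approximates this map uniformly. So $\Mscr$ is closed.
\end{proof}

\subsection{Flows, nonlinear Markov processes and cores}
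Let $\Pscr_0\subseteq\Pscr$. A \emph{time-homogeneous flow} is a family $\{\mu^\zeta\}_{\zeta\in\Pscr_0}$ of solutions to \eqref{NFPE} such that
\[
\mu^\zeta_0=\zeta,\qquad\mu^\zeta_t\in\Pscr_0,\qquad\mu^\zeta_{s+t}=\mu_t^{\mu^\zeta_s}\qquad(s,t\ge0).
\]
We call $\zeta$ \emph{stationary} if $\mu^\zeta_t=\zeta$ for all $t$. Laws $P^\zeta$ with $P^\zeta_t=\mu^\zeta_t$ form a \emph{nonlinear Markov process} \cite[Def.~3.3]{ABR} if, for all $\zeta,s,t$ and Borel sets $A$,
\[
P^\zeta(\pi_{s+t}\in A\,|\,\Fscr_s)=P^{\mu^\zeta_s}(\pi_t\in A\,|\,\pi_0=y)\big|_{y=\pi_s}\qquad P^\zeta\text{-a.s.}
\]
This is equivalent to the following condition:
\begin{equation}\label{NM}
\text{every $P^\zeta$ is Markov, and }P^\zeta\circ\Pi_s^{-1}=P^{\mu^\zeta_s}\text{ for all }s\ge0.
\end{equation}
Indeed, sufficiency is immediate, and necessity follows by iterating the defining identity over finitely many times.

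A \emph{time-inhomogeneous flow} consists of solutions $(\mu^{s,\zeta}_t)_{t\ge s}\subseteq\Pscr_0$, $(s,\zeta)\in[0,\infty)\times\Pscr_0$, with $\mu^{s,\zeta}_s=\zeta$ and $\mu^{s,\zeta}_t=\mu_t^{r,\mu^{s,\zeta}_r}$ for $s\le r\le t$. We translate all paths so that they start at time $0$. Laws $P^{s,\zeta}$ with $P^{s,\zeta}_t=\mu^{s,\zeta}_{s+t}$ then form a nonlinear Markov process in the sense of \cite[Def.~2.1]{RR} if and only if they are Markov and
\begin{equation}\label{NM2}
P^{s,\zeta}\circ\Pi_t^{-1}=P^{s+t,\,\mu^{s,\zeta}_{s+t}}\qquad(s,t\ge0,\ \zeta\in\Pscr_0).
\end{equation}

Finally, a family $\{\mu^z\}$ as in Theorem~\ref{thm:flow}(a) defines a time-homogeneous flow without stationary points on $\Pscr_0=\{\mu^z_t:t\ge0,\ z\in\R^d\}$. Laws $P^z$ with marginals $\mu^z$ are a \emph{nonlinear Markov core} \cite[Def.~3.6]{ABR} if the laws $P^{\mu^z_t}:=P^z\circ\Pi_t^{-1}$ form a nonlinear Markov process.

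\section{From convex sets of contractions to one evolution}\label{sec:select}

Let $I\subseteq\R$ be an interval and let $H_t$, $t\in I$, be separable Hilbert spaces.

\begin{definition}
A \emph{convex system} on $I$ is a family $C=(C_{s,t})_{s<t}$ of non-empty compact convex sets of linear contractions $H_s\to H_t$ such that
\[
C_{r,t}\,C_{s,r}\subseteq C_{s,t}\qquad(s<r<t).
\]
We set $C_{t,t}=\{\Id\}$. A \emph{subsystem} is a convex system $D$ with $D_{s,t}\subseteq C_{s,t}$ for all $s<t$, and $C$ is \emph{minimal} if it is its only subsystem. An \emph{evolution} in $C$ is a choice of operators $K_{s,t}\in C_{s,t}$ with $K_{r,t}K_{s,r}=K_{s,t}$ for all $s<r<t$.
\end{definition}

\begin{theorem}\label{thm:select}
Every convex system contains an evolution.
\end{theorem}

The interval $I$ is a locally finite union of adjacent compact intervals, and evolutions on these can be composed. So we may assume $I=[0,1]$. By compactness, the intersection of a totally ordered family of subsystems is a subsystem. Zorn's lemma therefore gives a minimal one. \emph{For the rest of this section, $C$ is a minimal convex system on $[0,1]$.} We have to show that all $C_{s,t}$ are singletons.

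Two elementary facts will be used repeatedly. Since composition is bilinear and separately continuous,
\begin{equation}\label{sep}
(\cco A)(\cco B)\subseteq\cco(AB)
\end{equation}
for sets $A,B$ of composable contractions. Moreover, for $g,g'\in H_s$ the set $C_{s,t}g\subseteq H_t$ is convex and weakly compact, and its Hausdorff distance from $C_{s,t}g'$ is at most $\|g-g'\|$.

\subsection{Step (1): First consequences of minimality}

\begin{lemma}\label{lem:restrict}
The restriction of $C$ to any interval $[p,q]\subseteq[0,1]$ is minimal.
\end{lemma}

\begin{proof}
Let $D$ be a subsystem of the restriction. For $s<t$ in $[0,1]$ put $s'=\max(s,p)$, $t'=\min(t,q)$ and
\[
C'_{s,t}=\cco\big(C_{t',t}\,D_{s',t'}\,C_{s,s'}\big)\quad\text{if }s'<t',\qquad C'_{s,t}=C_{s,t}\quad\text{otherwise}.
\]
We check that $C'_{r,t}C'_{s,r}\subseteq C'_{s,t}$ for $s<r<t$. This is clear if $s'\ge t'$. Otherwise it follows from \eqref{sep} and one of three inclusions: $C_{r,p}C_{s,r}\subseteq C_{s,p}$ if $r\le p$; $D_{r,t'}D_{s',r}\subseteq D_{s',t'}$ if $p<r<q$; and $C_{r,t}C_{q,r}\subseteq C_{q,t}$ if $r\ge q$. Hence $C'$ is a subsystem, so $C'=C$. On $[p,q]$ we have $C'=D$.
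\end{proof}

\begin{lemma}\label{lem:short}
For $s<1$ and $g\in H_s$, we have $\diam C_{s,t}g\to0$ as $t\downarrow s$.
\end{lemma}

\begin{proof}
Let $v(t)=\min\{\|h\|:h\in C_{s,t}g\}$ for $t>s$. As all operators are contractions, $v$ is non-increasing. Put $v_*=\lim_{t\downarrow s}v(t)$. On the interval $[s,1]$, replace each $C_{s,t}$ by $\{K\in C_{s,t}:\|Kg\|\le v_*\}$ and keep the sets $C_{r,t}$ with $r>s$. This gives a subsystem. By Lemma~\ref{lem:restrict}, $\|h\|\le v_*$ for all $h\in C_{s,t}g$. For $h,h'\in C_{s,t}g$ we obtain
\[
\|h-h'\|^2=2\|h\|^2+2\|h'\|^2-4\big\|\tfrac{h+h'}2\big\|^2\le4\big(v_*^2-v(t)^2\big).\qedhere
\]
\end{proof}

\subsection{Step (2): Rigid operators and fine chains}
Call $K\in C_{s,t}$ \emph{rigid} if, for every $S\subseteq C_{s,t}$ with $\cco S=C_{s,t}$, there are $K_n\in S$ such that $\|K_ng-Kg\|\to0$ for all $g\in H_s$.

\begin{lemma}\label{lem:rigid}
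Every $C_{s,t}$ contains a rigid operator.
\end{lemma}

\begin{proof}
Let $(e_j)$ be an orthonormal basis of $H_s$. The map $JK=(2^{-j}Ke_j)_j$ is affine and continuous from $C_{s,t}$ into the separable Hilbert space $\ell^2(H_t)$ with its weak topology. So $J(C_{s,t})$ is non-empty, convex and weakly compact. By a theorem of Lindenstrauss \cite{Lin}, such a set has a strongly exposed point $JK$. That is, there is a vector $y$ such that every sequence in $J(C_{s,t})$ which is maximizing for $\langle y,\cdot\rangle$ converges in norm to $JK$.

If $\cco S=C_{s,t}$, then $\langle y,\cdot\rangle$ has the same supremum on $J(S)$ and on $J(C_{s,t})$. Hence there are $K_n\in S$ with $K_ne_j\to Ke_j$ in norm for all $j$. For contractions this implies the claim.
\end{proof}

A \emph{grid} of $[p,q]$ is a closed set $G\subseteq[p,q]$ which contains $p$ and $q$ and is well-ordered by $<$. For $s\in G\setminus\{q\}$, let $s^+$ be the next point of $G$. Since $G$ is closed, each $t\in G\setminus\{p\}$ is either of the form $s^+$ or the supremum of $G\cap[p,t)$, and the intervals $[s,s^+)$ cover $[p,q)$.

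An \emph{orbit} on a set $G\subseteq[0,1]$ is a family of vectors $f_t\in H_t$, $t\in G$, with $f_t\in C_{s,t}f_s$ for all $s<t$ in $G$.

\begin{definition}
An \emph{$\varepsilon$-chain} from $(p,g)$ to $(q,h)$ is an orbit $f$ on a grid $G$ of $[p,q]$ such that $f_p=g$, $f_q=h$, and for every $s\in G\setminus\{q\}$:
\begin{enumerate}[label=(\roman*)]
\item $f_{s^+}=Kf_s$ for some rigid $K\in C_{s,s^+}$;
\item $s^+-s\le\varepsilon$ and $\diam C_{s,s^+}f_s\le\varepsilon$.
\end{enumerate}
For a finite non-empty set $F\subseteq H_p$, let $S^\varepsilon_{p,q}(F)$ be the set of $K\in C_{p,q}$ such that for each $g\in F$ there is an $\varepsilon$-chain from $(p,g)$ to $(q,Kg)$.
\end{definition}

If one $\varepsilon$-chain starts where another ends, their union is again an $\varepsilon$-chain.

\begin{lemma}\label{lem:dense}
We have $\cco S^\varepsilon_{p,q}(F)=C_{p,q}$ for all $\varepsilon>0$, $p<q$ and $F$.
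\end{lemma}

\begin{proof}
Fix $\varepsilon$ and omit it from the notation. We first show that $S_{p,q}(F)\ne\emptyset$. By transfinite recursion we choose strictly increasing times $t_\alpha\le q$ and operators $K_\alpha\in C_{p,t_\alpha}$ such that
\begin{equation}\label{rec}
K_\alpha\in C_{t_\beta,t_\alpha}K_\beta\qquad\text{for all }\beta<\alpha.
\end{equation}
Start with $t_0=p$ and $K_0=\Id$, and stop when $t_\alpha=q$. If $t_\alpha<q$, Lemma~\ref{lem:short} provides $t_{\alpha+1}\in(t_\alpha,q]$ with $t_{\alpha+1}-t_\alpha\le\varepsilon$ and $\diam C_{t_\alpha,t_{\alpha+1}}K_\alpha g\le\varepsilon$ for all $g\in F$. Put $K_{\alpha+1}=NK_\alpha$, where $N\in C_{t_\alpha,t_{\alpha+1}}$ is rigid. At a limit ordinal $\alpha$, let $t_\alpha=\sup_{\beta<\alpha}t_\beta$. By \eqref{rec}, the non-empty compact sets $C_{t_\beta,t_\alpha}K_\beta$ decrease in $\beta<\alpha$, and we take $K_\alpha$ in their intersection.

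A strictly increasing transfinite sequence of real numbers is countable, so $t_\alpha=q$ for some countable $\alpha$. Then $\{t_\beta:\beta\le\alpha\}$ is a grid, and $t_\beta\mapsto K_\beta g$ is an $\varepsilon$-chain for each $g\in F$. Thus $K_\alpha\in S_{p,q}(F)$.

Since $S_{p,q}(F\cup F')=S_{p,q}(F)\cap S_{p,q}(F')$, the compact convex sets
\[
D_{p,q}=\bigcap_F\cco S_{p,q}(F)
\]
are non-empty. We claim that they form a subsystem. Let $p<r<q$ and $N\in D_{r,q}$, and let $F\subseteq H_p$ be finite and non-empty. For $K\in S_{p,r}(F)$, joining chains gives $S_{r,q}(KF)\,K\subseteq S_{p,q}(F)$. Since $N\in\cco S_{r,q}(KF)$, it follows that
\[
NK\in\cco S_{p,q}(F).
\]
The operators $K$ with this last property form a closed convex set, which therefore contains $D_{p,r}$. As $F$ was arbitrary, $D_{r,q}D_{p,r}\subseteq D_{p,q}$. Minimality gives $D=C$.
\end{proof}

\subsection{Step (3): From chains to one orbit}

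\begin{lemma}\label{lem:refine}
Let $\delta,\varepsilon>0$, and let $f$ be a $\delta$-chain on a grid $G$ of $[p,q]$. Then there is an $\varepsilon$-chain $f'$ on a grid $G'\supseteq G$ of $[p,q]$ such that
\begin{equation}\label{close}
\|f'_t-f_t\|\le\varepsilon(t-p)\qquad\text{for all }t\in G.
\end{equation}
\end{lemma}

\begin{proof}
We construct $G'\cap[p,t]$, and $f'$ on this set, by transfinite recursion over $t\in G$. We start with $f'_p=f_p$.

Let $t=s^+$ in $G$, and write $f_t=Kf_s$ with $K$ rigid. By Lemma~\ref{lem:dense} and rigidity, there is $K'\in S^\varepsilon_{s,t}(\{f'_s\})$ with $\|K'f_s-Kf_s\|\le\varepsilon(t-s)$. Append an $\varepsilon$-chain from $(s,f'_s)$ to $(t,K'f'_s)$. Then
\[
\|f'_t-f_t\|\le\|K'(f'_s-f_s)\|+\|K'f_s-Kf_s\|\le\varepsilon(t-p).
\]

Now let $t=\sup(G\cap[p,t))$. The weakly compact sets $C_{s,t}f'_s$, $s\in G\cap[p,t)$, decrease in $s$. Since $f_t\in C_{s,t}f_s$ and \eqref{close} holds at $s$, each of them meets the closed ball of radius $\varepsilon(t-p)$ around $f_t$. Hence we can choose $f'_t$ in this ball and in all of these sets. For any $r<t$ in $G'$, pick $s\in G\cap(r,t)$. Then $f'_t\in C_{s,t}f'_s\subseteq C_{r,t}f'_r$, so $f'$ remains an orbit. Adding $t$ to the points chosen so far gives a grid of $[p,t]$. It creates no new pair of consecutive points, so $f'$ is an $\varepsilon$-chain on this grid.
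\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:select}]
Fix $p<q$ and $g\in H_p$. By Lemmas~\ref{lem:dense} and~\ref{lem:refine}, there are $2^{-n}$-chains $f^n$ on increasing grids $G_n$ of $[p,q]$ with $f^n_p=g$ and $\|f^{n+1}_t-f^n_t\|\le2^{-n-1}$ for $t\in G_n$. The set $G=\bigcup_nG_n$ is dense in $[p,q]$. For $t\in G$ the norm limit $f_t=\lim_nf^n_t$ exists, and $\|f_t-f^n_t\|\le2^{-n}$ on $G_n$. Since $C_{s,t}h$ is closed and $1$-Lipschitz in $h$, the family $f$ is an orbit on $G$, and
\begin{equation}\label{fine}
\diam C_{s,s^+}f_s\le3\cdot2^{-n}\qquad\text{for consecutive points $s<s^+$ of }G_n.
\end{equation}

For $r\in[p,q]\setminus G$, choose $f_r$ in the intersection of the decreasing weakly compact sets $C_{s,r}f_s$, $s\in G\cap[p,r)$. We claim that $f$ is an orbit on $[p,q]$. It remains to show that $f_t\in C_{r,t}f_r$ for $r\notin G$ and $t>r$.

First let $t\in G$, and let $n$ be so large that $t\in G_n$. There are consecutive points of $G_n$ with $s<r<s^+\le t$. Take any $K\in C_{r,s^+}$, and take $N\in C_{s^+,t}$ with $f_t=Nf_{s^+}$. Both $Kf_r$ and $f_{s^+}$ belong to $C_{s,s^+}f_s$. So \eqref{fine} gives $\|f_t-NKf_r\|\le3\cdot2^{-n}$. Letting $n\to\infty$, we find $f_t\in C_{r,t}f_r$. If $t\notin G$, pass through a point of $G\cap(r,t)$. This proves the claim.

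By the claim, the compact convex sets $\{K\in C_{s,t}:Kf_s=f_t\}$, $p\le s<t\le q$, are non-empty. They are stable under composition, so they equal $C_{s,t}$ by Lemma~\ref{lem:restrict}. In particular, $C_{p,q}g=\{f_q\}$. Since $g$ was arbitrary, $C_{p,q}$ is a singleton.
\end{proof}

\section{From one FPE to a nonlinear Markov process}\label{sec:lift}

\subsection{One solution}
Let $\mu$ be a solution to \eqref{FPE} and let $H_t=L^2(\mu_t)$. For $P\in\Mscr$ and $s<t$, define a contraction $K^P_{s,t}:H_s\to H_t$ by
\[
\langle K^P_{s,t}g,h\rangle=\E_P[g(\pi_s)h(\pi_t)],\qquad\text{that is,}\qquad(K^P_{s,t}g)(\pi_t)=\E_P[g(\pi_s)|\pi_t].
\]
The map $P\mapsto K^P_{s,t}$ is affine. It is continuous because bounded continuous functions are dense in $H_s$ and $H_t$. For $P,Q\in\Mscr$ and $s<r<t$, formula \eqref{glue} shows that $P'=P\otimes_r(Q\circ\Pi_r^{-1})$ satisfies $K^{P'}_{s,t}=K^Q_{r,t}K^P_{s,r}$. By Lemma~\ref{lem:M}, the sets
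\begin{equation}\label{CM}
C_{s,t}=\{K^P_{s,t}:P\in\Mscr\}
\end{equation}
therefore form a convex system on $[0,\infty)$.

\begin{lemma}\label{lem:realize}
For every evolution $(K_{s,t})$ in \eqref{CM} there is a Markov law $P\in\Mscr$ such that
\begin{equation}\label{fdd}
\E_P\prod_{i=0}^ng_i(\pi_{t_i})=\int g_n\,K_{t_{n-1},t_n}\big(g_{n-1}\cdots K_{t_1,t_2}(g_1K_{t_0,t_1}g_0)\big)\,d\mu_{t_n}
\end{equation}
for all $t_0<\dots<t_n$ and all bounded Borel functions $g_i$.
\end{lemma}

\begin{proof}
For $T=\{t_0<\dots<t_n\}$, let $\Mscr(T)$ be the set of $P\in\Mscr$ which satisfy \eqref{fdd}. It is non-empty: choose $Q^i\in\Mscr$ with $K^{Q^i}_{t_i,t_{i+1}}=K_{t_i,t_{i+1}}$, start from $Q^0$, and successively glue on $Q^i\circ\Pi_{t_i}^{-1}$ at time $t_i$. It is closed, since \eqref{fdd} prescribes a finite-dimensional distribution.

The operators $K_{s,t}$ preserve constants and integrals, and they form an evolution. Setting some of the $g_i$ equal to $1$, we see that $\Mscr(T')\subseteq\Mscr(T)$ for $T\subseteq T'$. By compactness, some $P$ belongs to all $\Mscr(T)$.

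Let $t_{n-1}=s$, $t_n=t$ and $\Phi=\prod_{i<n}g_i(\pi_{t_i})$. Then \eqref{fdd} gives $\E_P[\Phi\,g_n(\pi_t)]=\E_P[\Phi\,(K_{s,t}^*g_n)(\pi_s)]$. By the monotone class theorem, $P$ is Markov.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:SP}]
Apply Theorem~\ref{thm:select} to \eqref{CM}, and then Lemma~\ref{lem:realize}.
\end{proof}

\begin{remark}\label{rem:sharp}
Two natural strengthenings of Theorem~\ref{thm:SP} are false, already for $a=0$ and bounded $b$.
\begin{enumerate}[label=(\roman*)]
\item \emph{The filtration $(\Fscr_t)$ cannot be replaced by $(\Fscr_{t+})$.} Let $d=1$, $b(x)=\operatorname{sgn}x$ and $\mu_t=\frac12(\delta_{-t}+\delta_t)$. The only element of $\Mscr$ is the law of $t\mapsto\pm t$ with a fair random sign. The sign is $\Fscr_{0+}$-measurable, whereas $\pi_0=0$. In particular, the strong Markov property in its usual sense may fail.
\item \emph{The Markov law need not be unique} (compare \cite{BJ2}). Let $d=2$, and let $b=e_i$ on $\R e_i\setminus\{0\}$ for $i=1,2$, and $b=0$ elsewhere. Start at $Ue_i$, where $U$ and $i$ are independent and uniform on $[-2,-1]$ and $\{1,2\}$. Follow $b$, and on passing through the origin change the axis with probability $\theta$. The marginals do not depend on $\theta\in[0,1]$. All these laws are Markov, because at a fixed time the position a.s.\ determines either the past or the future.
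\end{enumerate}
\end{remark}

\subsection{Flows of solutions}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
The last sentence of (c) is Proposition~\ref{prop:stat} below. The condition in (c) is necessary by \eqref{NM}, and (a) is a case of (c) without stationary points. We prove (b) and the sufficiency in (c) together.

In case (c), let $Z=\Pscr_0$ and $\phi_t\zeta=\mu^\zeta_t$. In case (b), let $Z=[0,\infty)\times\Pscr_0$ and $\phi_t(s,\zeta)=(s+t,\mu^{s,\zeta}_{s+t})$. Then $\phi$ is a semiflow on $Z$. Each $\xi\in Z$ determines a solution, and hence a set $\Mscr^\xi$ of solution path laws, with $(\Mscr^\xi)_t=\Mscr^{\phi_t\xi}$.

A \emph{partial lift} consists of a set $Y\subseteq Z$ with $\phi_tY\subseteq Y$ for all $t$, and of Markov laws $P^\xi\in\Mscr^\xi$, $\xi\in Y$, with $P^\xi\circ\Pi_t^{-1}=P^{\phi_t\xi}$. The fixed points of $\phi$ carry a partial lift: in (c) this is the assumption, and in (b) there are none. By Zorn's lemma it has a maximal extension, with domain $Y$. In view of \eqref{NM} and \eqref{NM2}, it suffices to show $Y=Z$. Suppose that $\xi\notin Y$. In each of the following cases we enlarge $Y$, which is a contradiction.

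\smallskip\noindent\textbf{Case 1} (The trajectory of $\xi$ meets $Y$). Let $\tau=\inf\{t:\phi_t\xi\in Y\}$ and $\eta=\phi_\tau\xi$. Then $\phi_t\eta\in Y$ for all $t>0$.

Suppose first that $\eta\notin Y$. The sets $\{P\in\Mscr^\eta:P\circ\Pi_r^{-1}=P^{\phi_r\eta}\}$, $r>0$, are non-empty by gluing. They are compact and decrease as $r\downarrow0$. Let $P$ belong to all of them. For $0<r<s<t$ we have
\[
\E_P\big[h(\pi_t)\,\big|\,\sigma(\pi_{r'}:r\le r'\le s)\big]=\E_P[h(\pi_t)|\pi_s].
\]
Since paths are continuous, these $\sigma$-algebras generate $\Fscr_s$ as $r\downarrow0$. So $P$ has the Markov property at each $s>0$, and trivially at $s=0$. Hence $\eta$ can be added to $Y$ with $P^\eta=P$.

Now suppose that $\eta\in Y$, so that $\tau>0$. The map $t\mapsto\phi_t\xi$ is injective on $[0,\tau)$, since otherwise the trajectory would become periodic before reaching $Y$. By Theorem~\ref{thm:SP} there is a Markov law $Q\in\Mscr^\xi$. Add the points $\phi_t\xi$, $t<\tau$, with the laws $(Q\otimes_\tau P^\eta)\circ\Pi_t^{-1}$.

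\smallskip\noindent\textbf{Case 2} (The trajectory avoids $Y$ and is injective). Take a Markov law $Q\in\Mscr^\xi$, and add all points $\phi_t\xi$ with the laws $Q\circ\Pi_t^{-1}$.

\smallskip\noindent\textbf{Case 3} (The trajectory avoids $Y$ and is not injective). This occurs only in (c). The trajectory contains a periodic point $\eta$, which is not stationary because $\eta\notin Y$. By weak continuity it has a least period $\tau>0$, and $\phi_s\eta=\phi_t\eta$ if and only if $s-t\in\tau\mathbb Z$. Take a Markov law $Q^1\in\Mscr^\eta$ and put $Q^{n+1}=Q^1\otimes_\tau Q^n$. These laws are Markov, and $Q^{n+1}=Q^n$ on $\Fscr_{n\tau}$. So they determine a Markov law $P\in\Mscr^\eta$ with $P\circ\Pi_\tau^{-1}=P$. Add the points $\phi_t\eta$ with the laws $P\circ\Pi_t^{-1}$.
\end{proof}

\section{Stationary solutions}\label{sec:stat}

In this section $a$ and $b$ do not depend on time, and $\mu_t\equiv\zeta$ is a solution. Thus $a,b\in L^1(\zeta)$ and $\int L\varphi\,d\zeta=0$ for all $\varphi\in C^2_c(\R^d)$. The law given by Theorem~\ref{thm:SP} need not be shift-invariant, so a separate argument is required.

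\begin{proposition}\label{prop:stat}
If $a$ is invertible $\zeta$-a.e., then $\Mscr$ contains a Markov law $P$ with $P\circ\Pi_t^{-1}=P$ for all $t\ge0$.
\end{proposition}

For every stationary solution $\zeta$, the measure $(\det a)^{1/d}\zeta$ is absolutely continuous \cite[Sect.~1.5]{BKRS}. Under our assumption we may therefore write $\zeta=\rho\,dx$. The next lemma is proved by freezing the coefficients at a Lebesgue point and using a weak type estimate, an idea taken from De Philippis and Rindler \cite{DR}.

\begin{lemma}\label{lem:compact}
Let $a$ be invertible $\zeta$-a.e. Let $(v_n)$ be bounded in $L^\infty(\zeta)$, and assume that $|\int v_nL\varphi\,d\zeta|\le c\|\varphi\|_\infty$ for all $n$ and all $\varphi\in C_c^\infty(\R^d)$. Then $(v_n)$ has a subsequence which converges in $L^2(\zeta)$.
\end{lemma}

\begin{proof}
After passing to a subsequence, subtracting its weak$^*$ limit and rescaling, we may assume that $|v_n|\le1$ and $v_n\to0$ weakly$^*$. Let $w_n=v_n\rho$. Then $w_n$, $aw_n$ and $bw_n$ tend to $0$ weakly in $L^1(\R^d)$. By assumption, $\partial_{ij}(a_{ij}w_n)-\partial_i(b_iw_n)$ is a bounded sequence of finite measures. Since $|w_n|\le\rho$, it suffices to show that $w_n\to0$ locally in measure.

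Let $x_0$ be a Lebesgue point of $\rho$ and of $a\rho$ such that $\rho(x_0)>0$ and $A=a(x_0)$ is invertible. Almost every point of $\{\rho>0\}$ is of this kind. Let $B$ be a ball with centre $x_0$, and let $\chi\in C_c^\infty(2B)$ satisfy $1_B\le\chi\le1$. The product rule gives
\[
(1-A_{ij}\partial_{ij})(\chi w_n)=\nu_n+\operatorname{div}F_n+\partial_{ij}\big(\chi(a_{ij}-A_{ij})w_n\big).
\]
Here $\nu_n$ and $F_n$ are bounded sequences of measures, supported in $2B$, which tend to $0$ as distributions. Convolution with a fixed $L^1$ function maps such sequences to null sequences in $L^1$, as one sees by approximating it by test functions. The operator $1-A_{ij}\partial_{ij}$ has a fundamental solution $\Gamma\in W^{1,1}(\R^d)$. Consequently,
\[
\|\chi w_n-h_n\|_{L^1}\to0,\qquad\text{where }h_n:=\Gamma*\partial_{ij}\big(\chi(a_{ij}-A_{ij})w_n\big)\in L^1(\R^d).
\]
The Fourier multipliers $\xi_i\xi_j/(1+A\xi\cdot\xi)$ satisfy Mikhlin's condition, so they are of weak type $(1,1)$. We apply this to mollifications of $\chi(a-A)w_n$ and pass to the limit, using $h_n\in L^1$. For fixed $\delta>0$ this yields
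\[
\limsup_{n\to\infty}\big|B\cap\{|w_n|>\delta\}\big|\le\frac{c_A}{\delta}\int_{2B}|a-A|\rho\,dx=o(|B|)\qquad\text{as $B$ shrinks to }x_0.
\]

Given $\kappa>0$ and a bounded open set $U$, Vitali's theorem covers almost all of $U\cap\{\rho>0\}$ by disjoint balls $B\subseteq U$ for which the left-hand side is at most $\kappa|B|$. Since $w_n=0$ on $\{\rho=0\}$, summation and Fatou's lemma give $\limsup_n|U\cap\{|w_n|>\delta\}|\le\kappa|U|$. As $\kappa$ was arbitrary, the proof is complete.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stat}]
Call an operator on $L^2(\zeta)$ \emph{doubly stochastic} if it preserves positivity, constants and integrals. Such operators are contractions in $L^2(\zeta)$ and in $L^\infty(\zeta)$.

\smallskip\noindent\textbf{Step 1} (Approximate resolvents). Fix $Q\in\Mscr$. For $n\in\N$ and $0<\lambda\le n$, put
\[
V_n=\int_0^\infty e^{-nt}K^Q_{0,t}\,dt,\qquad R^n_\lambda=\sum_{k\ge0}(n-\lambda)^kV_n^{k+1}=V_n\big(\Id-(n-\lambda)V_n\big)^{-1}.
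\]
Then $nV_n$ and $\lambda R^n_\lambda$ are doubly stochastic, and $R^n_\lambda-R^n_\kappa=(\kappa-\lambda)R^n_\lambda R^n_\kappa$. Moreover,
\begin{equation}\label{res}
\int(\lambda\varphi-L\varphi)\,R^n_\lambda g\,d\zeta=\int\varphi g\,d\zeta,\qquad\varphi\in C^2_c(\R^d),\ g\in L^\infty(\zeta).
\end{equation}
For $\lambda=n$, this is the Laplace transform of the identity $\E_Q[g(\pi_0)(M^\varphi_t-M^\varphi_0)]=0$. For $\lambda<n$, it follows from $R^n_\lambda g=V_n(g+(n-\lambda)R^n_\lambda g)$.

\smallskip\noindent\textbf{Step 2} (The semigroup). By \eqref{res}, Lemma~\ref{lem:compact} applies to $(R^n_\lambda g)_n$ for bounded $g$. A diagonal argument and the resolvent identity give a subsequence along which $R^n_\lambda\to R_\lambda$ strongly for all $\lambda>0$. Because the convergence is strong, $(R_\lambda)$ satisfies the resolvent identity. It also satisfies \eqref{res}, and $\lambda R_\lambda$ is doubly stochastic.

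For bounded $g$, \eqref{res} gives $|\langle\lambda R_\lambda g-g,\varphi\rangle|\le\lambda^{-1}\|g\|_\infty\|L\varphi\|_{L^1(\zeta)}$. So the contractions $\lambda R_\lambda$ tend to $\Id$ weakly, hence strongly, as $\lambda\to\infty$. By the Hille--Yosida theorem, $(R_\lambda)$ is the resolvent of a strongly continuous semigroup $T_t=\lim_k(\frac ktR_{k/t})^k$, which is doubly stochastic. By \eqref{res} and the uniqueness of Laplace transforms,
\begin{equation}\label{semi}
\int\varphi\,T_tg\,d\zeta-\int\varphi g\,d\zeta=\int_0^t\!\!\int L\varphi\;T_rg\,d\zeta\,dr.
\end{equation}

\smallskip\noindent\textbf{Step 3} (The path law). Let $\gamma_t$ be the probability measure on $\R^d\times\R^d$ with $\int g(y)h(x)\,d\gamma_t(y,x)=\langle T_tg,h\rangle$. Both its marginals are $\zeta$, the curve $(\gamma_t)$ is weakly continuous, and $\gamma_0$ is carried by the diagonal. Sums of product test functions are dense in $C_c^2(\R^{2d})$. So \eqref{semi} shows that $(\gamma_t)$ solves the FPE on $\R^{2d}$ for the operator $L$ acting in the variable $x$.

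The superposition principle gives a solution $(Y,X)$ of the corresponding SDE with marginals $\gamma_t$. Its first component is constant in time, so $Y_t=Y_0=X_0$. Thus $(X_0,X_t)$ has law $\gamma_t$, and $Q':=\mathcal L(X)\in\Mscr$ satisfies $K^{Q'}_{0,t}=T_t$. Since $\Mscr_s=\Mscr$, the law $Q\otimes_sQ'$ shows that $T_t\in C_{s,s+t}$. Hence $K_{s,t}=T_{t-s}$ is an evolution in \eqref{CM}. The Markov law from Lemma~\ref{lem:realize} is shift-invariant by \eqref{fdd}.
\end{proof}

\begin{remark}
The conclusion of Proposition~\ref{prop:stat} also holds if the constant curve $\zeta$ satisfies the extremality hypothesis, by \cite[Thm.~3.8]{RR} with $\Pscr_0=\{\zeta\}$. In the time-homogeneous case, that hypothesis therefore has to be checked at most at the degenerate stationary points of the flow.
\end{remark}

\section{From one PDE to many nonlinear Markov cores}\label{sec:many}

\subsection{General solutions}

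\begin{proof}[Proof of Theorem~\ref{thm:many}]
Existence is Theorem~\ref{thm:flow}(a). Suppose that a law with marginals $\mu^z$ solves the martingale problems for two admissible pairs, with operators $L$ and $\hat L$. Then $\int_0^t(L_r-\hat L_r)\varphi(\pi_r)\,dr$ is a continuous martingale of finite variation, so it vanishes. Hence $L_t\varphi=\hat L_t\varphi$ holds $\mu^z_t\,dt$-a.e. Choosing $\varphi$ equal to $x_i$ or $x_ix_j$ on large balls shows that the coefficients agree $\mu^z_t\,dt$-a.e. So different pairs have different cores.

For the last assertion we use the perturbation from \cite[Lemma~4.3]{ABR}. Let $\mu^z_t=u(t,x)dx$ with $u>0$ a.e.\ on the open set $O$, and let $0\le f\in C_c^\infty(O)$. On $\{u>0\}$ put
\[
\hat a(x,\mu^z_t)=a(x,\mu^z_t)+\frac{f(t,x)}{u(t,x)}\,\Id,\qquad\hat b(x,\mu^z_t)=b(x,\mu^z_t)+\frac{\nabla f(t,x)}{u(t,x)},
\]
and leave all other values of the coefficients unchanged. This is well defined by injectivity. Condition \eqref{int} is preserved, since $f$ and $\nabla f$ are integrable. The weak formulation is preserved, since $\int(f\Delta\varphi+\nabla f\cdot\nabla\varphi)\,dx=0$. Thus $(\hat a,\hat b)$ is admissible, and different $f$ give different pairs.
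\end{proof}

\subsection{Porous medium and \texorpdfstring{$p$}{p}-Laplace equations}
Both equations have the form $\partial_tu+\operatorname{div}j(u)=0$, with $j(u)=-\nabla u^m$ and $j(u)=-|\nabla u|^{p-2}\nabla u$, respectively. Let $u^z$ be the Barenblatt solution with initial datum $\delta_z$.

\begin{corollary}
Let $m>1$ or $p>2$, respectively. For each $\beta\ge0$ there is a nonlinear Markov core for $\{u^z\}$ which consists of solution path laws to
\[
dX_t=\frac{j(u)+\beta\nabla u}{u}(t,X_t)\,dt+\sqrt{2\beta}\,dW_t,\qquad\mathcal L(X_t)=u(t,x)dx,\quad t>0,
\]
with drift $0$ on $\{u=0\}$. Laws belonging to different $\beta$ are mutually singular.
\end{corollary}

\begin{proof}
We have $u^z(t,x)=t^{-d\gamma}g(t^{-\gamma}|x-z|)$ and $j(u^z)=\gamma t^{-1}(x-z)u^z$; see \cite[Sects.~6 and~7]{ABR}. Here $1/\gamma$ equals $d(m-1)+2$ or $d(p-2)+p$, and $g$ is non-increasing, absolutely continuous and compactly supported. The support of $u^z(t,\cdot)$ determines $(t,z)$, which gives injectivity.

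The $L^1(\R^d)$-norms of $j(u^z)$ and $\nabla u^z$ are finite multiples of $t^{\gamma-1}$ and $t^{-\gamma}$. As $0<\gamma<1$, condition \eqref{int} holds. Both fields vanish a.e.\ on $\{u^z=0\}$, so an integration by parts shows that the coefficients are admissible. Now apply Theorem~\ref{thm:flow}(a). The laws are mutually singular because the quadratic variation is a.s.\ equal to $2\beta t\,\Id$.
\end{proof}

\section{Further Markov processes with prescribed marginals}\label{sec:kellerer}

The \emph{composition} of a coupling of $\mu_s,\mu_r$ and a coupling of $\mu_r,\mu_t$ is the law of $(X_s,X_t)$, where $(X_s,X_r,X_t)$ is the Markov chain with these two couplings.

\begin{corollary}\label{cor:couplings}
Let $I\subseteq\R$ be an interval and let $\mu_t$, $t\in I$, be probability measures on a Polish space. For $s<t$, let $\Gamma_{s,t}$ be a non-empty closed convex set of couplings of $\mu_s$ and $\mu_t$. Assume that compositions of elements of $\Gamma_{s,r}$ and $\Gamma_{r,t}$ belong to $\Gamma_{s,t}$. Then there is a Markov process $(X_t)_{t\in I}$ with $\mathcal L(X_s,X_t)\in\Gamma_{s,t}$ for all $s<t$.
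\end{corollary}

\begin{proof}
The sets $\Gamma_{s,t}$ are compact, because their marginals are fixed. To a coupling $\gamma$ associate the contraction $K:L^2(\mu_s)\to L^2(\mu_t)$ with $\langle Kg,h\rangle=\int g\otimes h\,d\gamma$. This map is affine, injective and continuous, and it takes compositions to products. So Theorem~\ref{thm:select} provides an evolution. The distributions defined by the right-hand side of \eqref{fdd} are consistent, and Kolmogorov's extension theorem gives the process. It is Markov as in the proof of Lemma~\ref{lem:realize}.
\end{proof}

\begin{corollary}[Kellerer's theorem in $\R^d$]
Let $\mu_t$, $t\in I$, be probability measures on $\R^d$ with finite first moments which increase in convex order. Then there is a martingale $(X_t)_{t\in I}$ with $\mathcal L(X_t)=\mu_t$ which is Markov in its natural filtration.
\end{corollary}

\begin{proof}
Let $\Gamma_{s,t}$ be the set of couplings $\gamma$ with $\int g(x)(y-x)\,d\gamma(x,y)=0$ for all bounded continuous $g$. These martingale couplings exist by Strassen's theorem \cite{Str}. The sets $\Gamma_{s,t}$ are convex and stable under composition. They are closed, because the fixed marginals make $y-x$ uniformly integrable. A Markov process all of whose two-dimensional marginals are martingale couplings is a martingale, so Corollary~\ref{cor:couplings} gives the claim.
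\end{proof}

The counterexamples of \cite{PRS} in $\R^4$ do not contradict this result. There the filtration is enlarged so as to satisfy the usual conditions, which gives a stronger notion of Markov process; compare Remark~\ref{rem:sharp}(i).

\begin{remark}
Let $(\mu_t)_{t\in[0,1]}$ be a curve of finite energy $\mathcal E$ in the quadratic Wasserstein space over $\R^d$. By \cite[Thm.~8.3.1]{AGS}, it solves the continuity equation for a field $b$ with $\int_0^1\!\int|b|^2d\mu_t\,dt=\mathcal E$. Extend it as a constant after time $1$. Theorem~\ref{thm:SP} with $a=0$ gives a Markov law on integral curves of $b$ with marginals $\mu_t$, and its expected kinetic energy is $\mathcal E$. Thus Markov minimal Lagrangian representatives, obtained in \cite{BJ2} for $d=1$, exist in every dimension.
\end{remark}

\end{document}
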